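\documentclass[reqno]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{prob}[thm]{Problem}

\numberwithin{equation}{section}

\DeclareMathOperator{\Iso}{Iso}
\DeclareMathOperator{\Jac}{Jac}
\newcommand{\R}{\mathbb R}
\newcommand{\Hn}{\mathcal H^n}
\newcommand{\Tr}{\mathcal T}
\newcommand{\step}[1]{\medskip\noindent\textit{#1.}}

\title[Berwald rigidity of Busemann spaces]{Berwald rigidity of Busemann spaces of nonpositive curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the tangent norm of a locally compact, geodesically complete Busemann space of nonpositive curvature is locally constant, up to isometry, on the set of regular points.
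No smoothness is assumed, and geodesics may branch.
This solves a problem of Fujioka and Gu.
A connected locally Busemann manifold therefore has a single tangent norm.
If this norm is Euclidean, the manifold is locally CAT($0$).
If it has a finite isometry group, the manifold is flat outside a closed set of codimension at least two.
If it belongs to a certain open dense set of norms and the dimension is at least three, the manifold is flat everywhere.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

A complete geodesic space has nonpositive curvature in the sense of Busemann, or is \textit{BNPC}, when $d(\gamma(t),\eta(t))$ is convex in $t$ for all constant-speed geodesics $\gamma$ and $\eta$.
The basic examples are CAT($0$) spaces and strictly convex normed spaces, and BNPC spaces are often regarded as the Finsler counterpart of CAT($0$) spaces.
Fujioka and Gu \cite{FG1} showed that BNPC manifolds have the same topological regularity as CAT($0$) manifolds.
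In \cite{FG2} they proved that, for locally compact spaces with extendable geodesics, almost every tangent cone is a strictly convex normed space.
A point with such a tangent cone is called \textit{regular}, and we call the cone its \textit{tangent norm}.

On a general Finsler manifold the tangent norm may vary freely.
Ivanov and Lytchak \cite{IL} discovered that Busemann convexity forbids this in the smooth category: the metric must be Berwald, so that parallel transport identifies the tangent norms isometrically.
Fujioka and Gu asked whether such rigidity survives in singular spaces \cite[Problem 8.4]{FG1}.
They also asked whether a space is almost isometric to its tangent cone near a regular point \cite[Problem 8.5]{FG1}.

We answer both questions affirmatively.
We then show that the tangent norm at a single point can determine the geometry of a whole manifold.

\subsection{Main results}\label{sec:main}

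A metric space is \textit{locally BNPC} if each point has a BNPC neighborhood.
Manifolds are topological manifolds without boundary, and no compatibility between the metric and a differentiable structure is required.
We write $\Iso(V)$ for the group of linear isometries of a normed space $V$.

\begin{thm}\label{thm:one}
Let $X$ be a connected, locally BNPC $n$-manifold.
Then the tangent cones at all regular points of $X$ are isometric to one normed space $V$.
The remaining points form a set of Hausdorff dimension at most $n-2$.
\end{thm}

We call $V$ the tangent norm of $X$.

\begin{thm}\label{thm:two}
Let $X$ be a connected, locally BNPC $n$-manifold with tangent norm $V$.
\begin{enumerate}
\item If $V$ is Euclidean, then $X$ is locally CAT($0$).
\item If $\Iso(V)$ is finite, then $X$ is locally isometric to $V$ outside a closed set of Hausdorff dimension at most $n-2$.
\end{enumerate}
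\end{thm}

We say that a normed space of dimension $n\ge3$ is \textit{generic} if it has no linear projection of norm one whose rank is between $2$ and $n-1$.
The generic norms on $\R^n$ form an open dense set \cite{BG}.

\begin{thm}\label{thm:gen}
Let $X$ be a connected, locally BNPC manifold of dimension at least $3$.
Suppose that the tangent cone at one point is a generic normed space $V$.
Then $X$ is locally isometric to $V$ at every point.
If $X$ is globally BNPC, it is isometric to $V$.
\end{thm}

\subsection{Comments}\label{sec:com}

By Theorem \ref{thm:gen}, most norms cannot occur in any curved or singular Busemann manifold of dimension at least three.
For example, a closed locally BNPC manifold with a generic tangent norm is finitely covered by a torus.

The singular set in Theorem \ref{thm:two}(2) cannot be removed.
A CAT($0$) cube complex with the piecewise $\ell^p$ metric is BNPC for $1<p<\infty$ \cite[Theorem D]{HHP}, and for cubical manifolds this metric is usually singular in codimension two.
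The finiteness assumption is also needed, as the Finsler products of $\R$ with the hyperbolic plane show.

For smooth Finsler manifolds, Theorems \ref{thm:one} and \ref{thm:two} follow from \cite{IL}; see \cite{Sz} for the classification of Berwald metrics.
The proof in \cite{IL} differentiates the geodesic equation, which is not available here.
When geodesics do not branch, normed tangent cones were found by Andreev \cite{An}, and Finsler structures were studied in \cite{FT} and \cite{FG3}.
The Riemannian structure of the regular part of a CAT($\kappa$) space is due to Lytchak and Nagano \cite{LN}.

When $\Iso(V)$ is infinite and $V$ is not Euclidean, we prove that the tangent norm is constant, but we do not classify the spaces.
See Section \ref{sec:prob}.

\subsection{General results}\label{sec:res}

Following \cite{FG1}, a \textit{GNPC space} is a separable, locally compact, locally BNPC space in which every geodesic is locally extendable.
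Locally BNPC manifolds are GNPC \cite[Proposition 3.6]{FG1}.
A map is \textit{$\varepsilon$-almost isometric} if it multiplies each distance by a factor in $[1-\varepsilon,1+\varepsilon]$.

\begin{thm}\label{thm:ber}
Let $p$ be a regular point of a GNPC space, with tangent cone $T_p$.
\begin{enumerate}
\item The tangent cones at all regular points near $p$ are isometric to $T_p$.
\item For every $\varepsilon>0$, some neighborhood of $p$ is $\varepsilon$-almost isometric to an open subset of $T_p$.
\end{enumerate}
\end{thm}

Thus the regular points are covered by disjoint open sets, each carrying one tangent norm.
This is the decomposition asked for in \cite[Problem 8.4]{FG1}.
Several pieces may occur, since two normed spaces can be glued at a point.
In the top dimension, however, the number of norms is locally finite.

\begin{thm}\label{thm:fin}
Up to isometry, only finitely many $n$-dimensional normed spaces occur as tangent cones of a compact $n$-dimensional GNPC space.
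\end{thm}

\begin{thm}\label{thm:flat}
Let $p$ be a regular point of a GNPC space.
If $\Iso(T_p)$ is finite, then a neighborhood of $p$ is isometric to an open subset of $T_p$.
\end{thm}

\subsection{Main tool}\label{sec:tool}

Let $\gamma$ be a geodesic between regular points $x$ and $y$ in a space of dimension $n$.
Moving the endpoints gives a $2n$-dimensional space of ``Jacobi fields'' along $\gamma$.
For almost all $x$ and $y$, the length of such a field at time $t$ is a seminorm $N_t$ of rank at most $n$, and $N_t$ is convex in $t$.
Our key lemma says that, if the fields vanishing at $x$ vanish nowhere else, then the normed spaces defined by $N_0$ and $N_1$ are isometric.
As in Petrunin's parallel transport for Alexandrov spaces \cite{Pe}, the isometry is a limit of compositions of maps along fine subdivisions of $\gamma$.
Here the maps are linear contractions, and a telescoping inequality for determinants shows that their composition loses no volume in the limit.

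The main difficulty is that the hypothesis of this lemma can fail on a set of positive measure.
If five squares meet at a vertex, an open set of geodesics passes through that vertex.
Moreover, singular points may be dense, as they are on some CAT($0$) surfaces.
We do not analyze these degenerate geodesics directly.
Instead, the area formula shows that near a regular point most geodesics from a typical point are nondegenerate.
Any two nearby typical points are then joined to a common third point by nondegenerate geodesics, which proves Theorem \ref{thm:ber}.
Comparing a degenerate geodesic with many such third points gives Theorem \ref{thm:flat}.
The singular points are handled by repeated blow-up, in the manner of Federer's dimension reduction.

\step{Organization}
Section \ref{sec:pre} collects background and constructs charts.
Section \ref{sec:key} contains the two key lemmas.
In Section \ref{sec:par} we construct parallel transport and prove Theorems \ref{thm:ber}--\ref{thm:flat}.
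Section \ref{sec:cone} studies singular tangent cones, and Section \ref{sec:prf} proves Theorems \ref{thm:one}--\ref{thm:gen}.
Section \ref{sec:prob} states two remaining problems.

\section{Preliminaries}\label{sec:pre}

\subsection{Normed spaces}\label{sec:norm}

All normed spaces are finite-dimensional.
We normalize the Hausdorff measure $\Hn$ as usual.
A ball of radius $r$ in any $n$-dimensional normed space then has measure $\omega_nr^n$, where $\omega_n$ is the volume of the Euclidean unit ball \cite{Ki}.

A nonzero vector $u$ is \textit{smooth} if the norm is differentiable at $u$.
The differential $\xi_u$ has dual norm one, and $\xi_{-u}=-\xi_u$.
Almost every vector is smooth.
If the norm is strictly convex and $c\neq0$, then
\begin{equation}\label{eq:half}
\{u:\xi_u(c)<0\}\text{ has exactly half the measure of each ball centered at }0.
\end{equation}
Indeed, the norm has a unique minimum on each line parallel to $c$.
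Hence $\xi_u(c)\ne0$ for almost all $u$, and the map $u\mapsto-u$ reverses the sign.

\begin{lem}\label{lem:mu}
Let $V$ and $V'$ be normed spaces with $\dim V\le\dim V'$.
For every $\varepsilon'>0$ there is $\varepsilon>0$ such that each $\varepsilon$-almost isometric map $V'\to V$ fixing $0$ is $\varepsilon'$-close, on the unit ball, to a linear isometry from $V'$ onto $V$.
\end{lem}

\begin{proof}
By the Arzel\`a--Ascoli theorem it suffices to treat a distance-preserving map.
Such a map is onto by invariance of domain, and linear by the Mazur--Ulam theorem.
\end{proof}

\subsection{GNPC spaces and tangent cones}\label{sec:tan}

We write $|xy|$ or $d(x,y)$ for the distance.
An open ball in a GNPC space is \textit{tiny} if the concentric closed ball of ten times its radius is compact and BNPC.
In a tiny ball, two points $x,y$ are joined by a unique geodesic $\gamma_{xy}:[0,1]\to X$.
Distance functions are convex there, and geodesics extend within the larger ball; see \cite[Section 2]{FG1}.

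By a \textit{cone} we mean a proper, geodesically complete BNPC space with a vertex $o$ and maps $\delta_\lambda$, $\lambda>0$, with the following properties.
The map $\delta_\lambda$ multiplies distances by $\lambda$, and $\lambda\mapsto\delta_\lambda u$ is the unique ray from $o$ through $u$.
We use the following results of Fujioka and Gu \cite[Theorems 1.1--1.4, 1.6, 1.7 and Lemma 3.3]{FG2}.

\begin{thm}\label{thm:fg}
Let $X$ be a GNPC space.
\begin{enumerate}
\item For each $p$, the spaces $(\lambda X,p)$ converge as $\lambda\to\infty$ to a cone $(T_p,o)$.
It consists of the initial velocities $\log_px$ of the geodesics $\gamma_{px}$ and their multiples, with
\[d(\log_px,\log_py)=\lim_{t\to0}t^{-1}d(\gamma_{px}(t),\gamma_{py}(t)).\]
In a tiny ball, $\log_p$ is $1$-Lipschitz, preserves the distance from the center, and maps $\bar B(p,r)$ onto $\bar B(o,r)$.
\item The Hausdorff and topological dimensions of $X$ equal the supremum of the dimensions of open subsets homeomorphic to Euclidean balls.
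Small balls around $p$ have the same dimension as $T_p$.
\item Regular points are dense.
Those with $\dim T_p=k$ lie in an open subset that is a Lipschitz $k$-manifold.
The nonregular points with $\dim T_p=k$ form a set of Hausdorff dimension at most $k-1$.
\item Let $k\ge1$.
For $p$ outside a set of Hausdorff dimension at most $k-1$, the cone $T_p$ is bi-Lipschitz equivalent to $W\times Q$.
Here $W\subset T_p$ is a normed space of dimension at least $k$, and $Q$ is a cone with no nonbranching line through its vertex.
\end{enumerate}
\end{thm}

In particular, in an open set of dimension $n$, $\Hn$-almost every point is regular with an $n$-dimensional tangent norm.

\begin{lem}\label{lem:mfd}
Let $X$ be a locally BNPC $n$-manifold.
Then $T_p\setminus\{o\}$ is homotopy equivalent to $S^{n-1}$ for every $p$.
The nonregular points form a set of Hausdorff dimension at most $n-2$.
\end{lem}

\begin{proof}
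Small metric spheres in $X$ are homotopy equivalent to $S^{n-1}$ \cite[Theorems 1.1, 1.5]{FG1}.
The homotopy type of a small metric sphere is stable under Gromov--Hausdorff convergence of tiny balls \cite[Lemma 7.16]{FG1}.
Applying this to the rescalings at $p$ gives the first statement.

For the second we may assume $n\ge2$ and apply Theorem \ref{thm:fg}(4) with $k=n-1$.
If $Q$ is a point, then $p$ is regular.
Otherwise $Q$ is one-dimensional, and so it is a union of $m\ge3$ rays from its vertex.
Then $T_p\setminus\{o\}$ is homotopy equivalent to a wedge of $m-1\ge2$ spheres, which is impossible.
\end{proof}

\subsection{Lipschitz maps}\label{sec:lip}

Let $f$ be a Lipschitz map from an open subset of $\R^d$ to a metric space $Z$.
Kirchheim \cite{Ki} proved that at almost every $z$ there is a seminorm $N$, the \textit{metric differential}, such that
\begin{equation}\label{eq:md}
d(f(z'),f(z''))=N(z'-z'')+o(|z'-z|+|z''-z|).
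\end{equation}
He also proved the area formula for such maps.
It implies that the set where $N$ is not a norm has $\mathcal H^d$-null image.
If $N$ is a norm almost everywhere, then preimages of $\mathcal H^d$-null sets are null.
Applied to $(n+1)$-dimensional slices, it shows that $N$ has rank at most $n$ almost everywhere if $\mathcal H^{n+1}(Z)=0$.

\subsection{Charts}\label{sec:chart}

The following is a version of the usual strainer construction; compare \cite{LN} and \cite{FG1}.
Using smooth directions of the norm makes the chart almost affine.

\begin{lem}\label{lem:chart}
Let pointed GNPC spaces $(X_j,p_j)$ converge to $(V,0)$, where $V$ is a strictly convex normed space.
Suppose that for each $R$, the ball $B(p_j,R)$ is tiny for large $j$.
Given $\varepsilon>0$, for large $j$ there is a map $\Phi:B(p_j,1)\to V$ with the following properties.
Its coordinates are linear combinations of convex functions.
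For every unit-speed geodesic $\gamma$ in $B(p_j,1)$ there is a unit vector $v\in V$ with
\begin{equation}\label{eq:chart}
\|\Phi\gamma(t)-\Phi\gamma(s)-(t-s)v\|\le\varepsilon|t-s|\qquad\text{for all }s,t.
\end{equation}
\end{lem}

\begin{proof}
By \eqref{eq:half} there are smooth unit vectors $u_1,\dots,u_n$ such that the functionals $\xi_i=\xi_{u_i}$ form a basis of $V^*$.
Fix $\eta>0$.
Choose $R$ so large that $\|z+Ru_i\|-R$ is within $\eta$ of $\xi_i(z)$ for $\|z\|\le3$.
Take $q_i\in X_j$ converging to $-Ru_i$, and put $f_i=d(q_i,\cdot)-R$.

Extend $\gamma$ by length one at each end.
Since geodesics in $V$ are straight, for large $j$ the extension is $\eta$-close to a straight segment with some unit velocity $v$.
This holds uniformly in $\gamma$.
Thus the convex function $f_i\gamma$ is within $3\eta$ of an affine function of slope $\xi_i(v)$.
By convexity, its difference quotients on the original interval are within $6\eta$ of $\xi_i(v)$.
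For small $\eta$, the map $\Phi=(\xi_1,\dots,\xi_n)^{-1}\circ(f_1,\dots,f_n)$ satisfies \eqref{eq:chart}.
\end{proof}

The map $\Phi$ is $\varepsilon$-almost isometric, and it has one-sided derivatives along geodesics.
By Theorem \ref{thm:fg}(1), these define an $\varepsilon$-almost isometric map
\[D_x\Phi:T_x\to V.\]

Let $p$ be a regular point, and apply the lemma to the rescalings of $X$ at $p$.
After scaling back, we get a map from a small ball around $p$ to $T_p$ satisfying \eqref{eq:chart}.
It is an open embedding by Theorem \ref{thm:fg}(3) and invariance of domain.
We call it an \textit{$\varepsilon$-chart} at $p$.
This proves Theorem \ref{thm:ber}(2).
If $n=\dim T_p$, every ball in the domain of the chart satisfies
\begin{equation}\label{eq:vol}
\Hn(B(x,r))\le\Bigl(\frac{1+\varepsilon}{1-\varepsilon}\Bigr)^n\omega_nr^n.
\end{equation}
Lemma \ref{lem:mu}, applied to $D_x\Phi$, gives the following.

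\begin{cor}\label{cor:cont}
If a regular point $p$ is a limit of regular points whose tangent cones are isometric to $V$, then $T_p$ is isometric to $V$.
\end{cor}

\section{Key lemmas}\label{sec:key}

\subsection{Convex families of seminorms}\label{sec:semi}

The first lemma is pure linear algebra.
For a linear map $P$ between $n$-dimensional normed spaces, let $\Jac P$ be the factor by which it multiplies $\Hn$.
This is multiplicative, and equals $|\det P|$ for an endomorphism.
If $\|P\|\le1$, then $\Jac P\le1$, with equality only when $P$ is an isometry.

\begin{lem}\label{lem:semi}
Let $N_t$, $0\le t\le1$, be seminorms of rank at most $n$ on a $2n$-dimensional space $W$.
Suppose that $t\mapsto N_t(w)$ is continuous and convex for each $w$.
Put $L_t=\ker N_t$ and $E_t=W/L_t$, and assume
\[L_0\cap L_t=\{0\}\qquad\text{for all }t>0.\]
Then there is a linear isometry $P:E_1\to E_0$.

If $a,b\in W$ satisfy $N_t(\alpha a+\beta b)=|\alpha(1-t)+\beta t|$ for all $\alpha,\beta,t$, then $P$ can be chosen to map the class of $b$ to the class of $a$.
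\end{lem}

\begin{proof}
Since $\dim L_t\ge n$, the assumption shows that $\dim L_t=n$ for all $t$, and that $L_0\to E_t$ is an isomorphism for $t>0$.

\step{Step 1}
We show that $W=L_s\oplus L_t$ whenever $s\ne t$.
Otherwise, for some $w\ne0$, the zero set of $s\mapsto N_s(w)$ is an interval $[s_1,s_2]$ with $0<s_1<s_2$.
For $0<t<s_1$, choose $w'\in L_0$ with $w'-w\in L_t$.
Then $w'\ne0$.
The convex function $s\mapsto N_s(w'-w)$ vanishes at $t$ and equals $N_s(w')$ on $[s_1,s_2]$.
Hence
\[N_{s_2}(w')\ge\frac{s_2-t}{s_1-t}\,N_{s_1}(w').\]
As $t\to s_1$, this contradicts the equivalence of the norms $N_{s_1}$ and $N_{s_2}$ on $L_0$.

\step{Step 2}
Fix a large integer $m$.
Write $E^i=E_{i/m}$, and let $w^i$ be the class of $w$ in $E^i$.
By Step 1, for $0<i<m$ there are unique linear maps $P_i:E^{i+1}\to E^i$ and $Q_i:E^{i-1}\to E^i$ such that
\begin{equation}\label{eq:three}
2w^i=Q_iw^{i-1}+P_iw^{i+1}\qquad\text{for all }w\in W.
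\end{equation}
Taking $w^{i-1}=0$ and using convexity gives $\|P_i\|\le1$.
Likewise $\|Q_i\|\le1$.

For $w\in L_0$, the function $N_t(w)$ is nondecreasing.
Let $j(t)$ be the Jacobian of the projection $(L_0,N_1)\to E_t$.
It is continuous, nondecreasing, and positive for $t>0$.
Put $j_i=j(i/m)$.
For $i\ge2$, let $G_i:E^i\to E^{i-1}$ be the map sending $w^i$ to $w^{i-1}$ for $w\in L_0$.
Then $\|G_i\|\le1$ and $\Jac G_i=j_{i-1}/j_i$.
The endomorphism $C_i=Q_iG_i$ of $E^i$ therefore satisfies
\[\|C_i\|\le1,\qquad|\det C_i|\le j_{i-1}/j_i.\]
Its complex eigenvalues $\lambda_1,\dots,\lambda_n$ lie in the closed unit disc, so
\[|\det(2-C_i)|\ge\prod_k(2-|\lambda_k|)\ge1+\sum_k(1-|\lambda_k|)\ge2-|\det C_i|.\]
For $w\in L_0$, equation \eqref{eq:three} reads $(2-C_i)w^i=P_iw^{i+1}$.
Taking Jacobians, we get
\[j_{i+1}\Jac P_i=j_i\,|\det(2-C_i)|\ge2j_i-j_{i-1}.\]
Equivalently,
\begin{equation}\label{eq:tele}
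(1-\Jac P_i)\,j_{i+1}\le j_{i+1}-2j_i+j_{i-1}.
\end{equation}

\step{Step 3}
Fix a rational $s\in(0,1)$, and let $m\to\infty$ through integers for which $k=sm$ is an integer.
The right-hand side of \eqref{eq:tele} telescopes, and so
\[\sum_{i=k}^{m-1}(1-\Jac P_i)\le\frac{j(1)-j(1-1/m)}{j(s)}\longrightarrow0.\]
Thus $P_kP_{k+1}\cdots P_{m-1}:E_1\to E_s$ has norm at most one, and its Jacobian tends to one.
A subsequence converges to an isometry.
Now identify $E_s$ with $(L_1,N_s)$ and let $s\to0$.
A further limit is an isometry $P:E_1\to E_0$.

For the last statement, put $e=a+b$.
If $w=\alpha a+\beta b$, its class in $E_t$ is $\alpha(1-t)+\beta t$ times the class of $e$.
Taking such a $w\neq0$ with $w^{i-1}=0$ in \eqref{eq:three} gives $P_ie^{i+1}=e^i$.
Hence $P$ maps the class of $e$ to the class of $e$.
Since $a\in L_1$ and $b\in L_0$, this is the assertion.
\end{proof}

\subsection{First variation}\label{sec:var}

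The second lemma bounds a side of a triangle from both directions.

\begin{lem}\label{lem:tri}
Let $x,y,z$ be distinct regular points of a tiny ball.
Suppose that $u=\log_yz\in T_y$ and $u'=-\log_zy\in T_z$ are smooth vectors.
Put $v=-\log_yx$ and $w=-\log_zx$.
Then
\[\|\log_xz-\log_xy\|\le|yz|\le\xi_{u'}(w)-\xi_u(v).\]
\end{lem}

\begin{proof}
The first inequality holds because $\log_x$ is $1$-Lipschitz.
For the second, rescale $u$ and $u'$ to unit length and fix $R>0$.
For small $s>0$, extend the segment $yz$ by length $Rs$ at both ends, to points $y_s$ and $z_s$.
By strict convexity of $T_y$ and $T_z$, the extensions start in the directions $-u$ and $u'$.
Hence
\begin{align*}
d(y_s,\gamma_{xy}(1-s))&=s\|Ru-v\|+o(s),\\
d(z_s,\gamma_{xz}(1-s))&=s\|Ru'+w\|+o(s).
\end{align*}
Busemann convexity gives $d(\gamma_{xy}(1-s),\gamma_{xz}(1-s))\le(1-s)|yz|$.
The sum of these three distances is at least $|y_sz_s|=|yz|+2Rs$.
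Letting $s\to0$, we obtain
\[|yz|\le(\|Ru'+w\|-R)+(\|Ru-v\|-R).\]
Now let $R\to\infty$.
\end{proof}

\section{Parallel transport}\label{sec:par}

\subsection{Definition and existence}\label{sec:pardfn}

\begin{dfn}\label{dfn:link}
Two distinct regular points $x,y$ of a tiny ball are \textit{linked} if some linear isometry from $T_x$ onto $T_y$ maps $\log_xy$ to $-\log_yx$.
\end{dfn}

\begin{prop}\label{prop:par}
Let $B$ be a tiny ball of dimension $n\ge1$.
Then $\Hn$-almost every $x\in B$ is regular, with $\dim T_x=n$, and has the following property.
There is a measurable set $\Lambda_x\subset B$ of points linked to $x$ such that $\log_x\Lambda_x$ contains almost all of $B(o,r)$ whenever $B(x,r)\subset B$.
\end{prop}

We call such a point $x$ \textit{typical} in $B$.
Since $\log_x$ is $1$-Lipschitz, we may delete any null set from $\Lambda_x$, and
\begin{equation}\label{eq:low}
\Hn(\Lambda_x\cap B(x,r))\ge\omega_nr^n.
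\end{equation}

\begin{proof}
Countably many $n$-dimensional charts cover almost all of $B$.
Fix two of them, $\Phi$ and $\Psi$, and use them as coordinates for $x$ and $y$, respectively.
The maps
\[m_t(x,y)=\gamma_{xy}(t)\]
are Lipschitz by Busemann convexity.
For almost every $(x,y)$ with $x\ne y$, both points are regular and, for each rational $t\in[0,1]$, the map $m_t$ has a metric differential $N_t$ of rank at most $n$ on $W=\R^n\times\R^n$.
Each function $t\mapsto N_t(w)$ is convex, being a limit of convex functions.
Hence the family extends to all $t\in[0,1]$, convexly and with the same rank bound, and it is continuous on $(0,1)$.

Here $L_0=\{0\}\times\R^n$ and $L_1=\R^n\times\{0\}$.
By \eqref{eq:md} and Theorem \ref{thm:fg}(1), the maps $D_x\Phi$ and $D_y\Psi$ preserve distances as maps to $E_0$ and $E_1$.
They are therefore linear isometries $T_x\to E_0$ and $T_y\to E_1$.

\step{Step 1}
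We show that $N_t$ is continuous at $t=0$ and $t=1$ for almost every $(x,y)$.
Fix $y$ and a closed coordinate ball $K$ in the domain of $\Phi$.
The maps $h_t=m_t(\cdot,y)$ converge uniformly to the identity.
By Brouwer's theorem, $h_t(K)$ contains any given compact subset of the interior of $K$ when $t$ is small.
Let $J_t(x)$ be the Jacobian of the identity map $(L_1,N_0)\to(L_1,N_t)$, taken to be zero if $N_t$ is degenerate on $L_1$.
The area formula gives
\[\liminf_{t\to0}\int_KJ_t\,d\Hn\ge\Hn(K).\]
On $L_1$, the seminorms $N_t$ are nonincreasing in $t$.
Hence $J_t\le1$, and $J_t$ increases to $1$ almost everywhere as $t\to0$.
It follows that $N_t\to N_0$ on $L_1$.
On $L_0$ we have $N_t\le tN_1$.
Thus $N_t\to N_0$ on $W$.
The case $t=1$ is symmetric.

\step{Step 2}
Suppose in addition that $\log_x$ has a nondegenerate metric differential $N$ at $y$.
Busemann convexity gives
\[d(m_t(x,y),m_t(x,y'))\ge t\,d(\log_xy,\log_xy').\]
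Hence $N_t\ge tN$ on $L_0$, and Lemma \ref{lem:semi} applies.
Put
\[a=|xy|^{-1}(D_x\Phi(\log_xy),0),\qquad b=|xy|^{-1}(0,-D_y\Psi(\log_yx)).\]
Sliding the endpoints inward along $\gamma_{xy}$ only reparametrizes a part of this geodesic.
Applying \eqref{eq:md} to two such slides gives $N_t(\alpha a+\beta b)=|\alpha(1-t)+\beta t|$ for all $\alpha,\beta$.
Lemma \ref{lem:semi} now shows that $x$ and $y$ are linked.

\step{Step 3}
By Fubini's theorem, almost every $x$ is linked to almost every $y$ at which the metric differential of $\log_x$ is nondegenerate.
Let $\Lambda_x$ be this set of points $y$, with the exceptional null set removed.
By the area formula, $\log_x(B\setminus\Lambda_x)$ is null.
Since $\log_x$ maps balls onto balls, the proposition follows.
\end{proof}

\subsection{Constancy of the norm}\label{sec:const}

\begin{proof}[Proof of Theorem \ref{thm:ber}]
Part (2) was proved in Section \ref{sec:chart}.
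For (1), we may assume $n=\dim T_p\ge1$.
By \eqref{eq:vol}, there is a tiny ball $B(p,4r)$ in which every ball of radius $\rho$ has measure at most $\frac32\omega_n\rho^n$.
Choose $s\in(0,r)$ with $\frac32(r+s)^n<2r^n$.

Let $x,x'\in B(p,s/2)$ be typical.
By \eqref{eq:low}, both $\Lambda_x\cap B(x,r)$ and $\Lambda_{x'}\cap B(x',r)$ have measure at least $\omega_nr^n$.
They lie in $B(x,r+s)$, whose measure is less than $2\omega_nr^n$.
So they intersect, and $T_x$ is isometric to $T_{x'}$.
Typical points are dense in $B(p,s/2)$.
By Corollary \ref{cor:cont}, all regular points of this ball have isometric tangent cones.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fin}]
Suppose that the points $x_j$ have pairwise nonisometric $n$-dimensional tangent norms.
After passing to a subsequence, the balls $B(x_j,3r)$ lie in one tiny ball $B$, for some $r>0$.
By Theorem \ref{thm:ber}, we may move each $x_j$ slightly so that it is typical in $B$.
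Let $K_j$ be the closure of $\Lambda_{x_j}\cap B(x_j,r)$.
Then $\log_{x_j}K_j=\bar B(o,r)$.
By John's ellipsoid theorem, $K_j$ has a $\sqrt n$-Lipschitz map to $\R^n$ whose image contains the Euclidean ball of radius $r$.

A subsequence of the $K_j$ converges in the Hausdorff distance to a compact set $K$ with the same property.
Thus $\Hn(K)>0$, and $K$ contains a regular point $q$.
Each neighborhood of $q$ meets $\Lambda_{x_j}$ for all large $j$ in the subsequence.
By Theorem \ref{thm:ber}, these $T_{x_j}$ are all isometric to $T_q$, a contradiction.
\end{proof}

\subsection{Flatness}\label{sec:flat}

\begin{proof}[Proof of Theorem \ref{thm:flat}]
Put $V=T_p$, $n=\dim V\ge1$ and $\kappa=2^{-n-4}$.
Call a vector $v\in V$ \textit{free} if
\[\|hv-v\|\ge\eta\|v\|\qquad\text{for all }h\in\Iso(V)\setminus\{1\}.\]
Since $\Iso(V)$ is finite, we can fix $\eta>0$ so that the free vectors fill a proportion at least $1-\kappa$ of the unit ball.

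Let $\Phi$ be an $\varepsilon$-chart on a tiny ball $B=B(p,10r_0)$.
By Theorem \ref{thm:ber}, we may assume that all regular tangent cones in $B$ are isometric to $V$.
Take $\varepsilon<\eta/8$ so small that the constant in \eqref{eq:vol} is at most $1+\kappa$.
By Lemma \ref{lem:mu}, we may also assume that for each regular $x\in B$ there is a linear isometry $\theta_x:T_x\to V$ that is $\eta/8$-close to $D_x\Phi$ on the unit ball.
Put
\[\ell(x,y)=\theta_x(\log_xy)\in V.\]
We call a pair of regular points \textit{symmetric} if $\ell(y,x)=-\ell(x,y)$.

By \eqref{eq:chart}, every pair of regular points satisfies $\|\ell(x,y)+\ell(y,x)\|\le\frac\eta2|xy|$.
If $x$ and $y$ are linked, then $-\ell(y,x)=h\ell(x,y)$ for some $h\in\Iso(V)$.
If moreover $\ell(x,y)$ is free, then $h=1$ and the pair is symmetric.
For typical $x$, let $S_x$ be the set of $y\in\Lambda_x$ for which $\ell(x,y)$ is smooth and free.
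Proposition \ref{prop:par} and \eqref{eq:vol} give
\begin{equation}\label{eq:most}
\Hn(B(x,r)\setminus S_x)\le2\kappa\omega_nr^n\qquad\text{if }B(x,r)\subset B.
\end{equation}

Suppose that $x,y,z$ are distinct regular points, that $(x,z)$ and $(y,z)$ are symmetric, and that $u=\ell(y,z)$ is smooth.
Then Lemma \ref{lem:tri} reads
\begin{equation}\label{eq:tri}
\|\ell(x,z)-\ell(x,y)\|\le|yz|\le\xi_u\bigl(\ell(x,z)+\ell(y,x)\bigr).
\end{equation}

\step{Step 1}
We show that every pair of distinct typical points $x,y\in B'=B(p,r_0)$ is symmetric.
Put $c=\ell(x,y)+\ell(y,x)$ and $r=|xy|$.
For $z\in S_x\cap S_y$, inequality \eqref{eq:tri} applies.
Its left-hand side is at least $\xi_u(\ell(x,z)-\ell(x,y))$.
Therefore
\[\xi_u(c)\ge0,\qquad u=\ell(y,z).\]
Since $B(y,r)\subset B(x,2r)$, it follows from \eqref{eq:most} that
\[\Hn\bigl(B(y,r)\setminus(S_x\cap S_y)\bigr)\le2\kappa(1+2^n)\omega_nr^n\le\tfrac14\omega_nr^n.\]
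The map $\ell(y,\cdot)$ is $1$-Lipschitz and sends $B(y,r)$ onto $B(0,r)$.
Hence $\xi_u(c)\ge0$ on at least three quarters of $B(0,r)$.
By \eqref{eq:half}, $c=0$.

\step{Step 2}
Fix a typical $x\in B'$, and let $\psi=\ell(x,\cdot)$ on $B'$.
Let $y,z\in B'\setminus\{x\}$ be typical, with $\ell(y,z)$ smooth.
By Step 1, inequality \eqref{eq:tri} applies, and its right-hand side is $\xi_u(\psi z-\psi y)\le\|\psi z-\psi y\|$.
Thus
\begin{equation}\label{eq:iso}
\|\psi z-\psi y\|=|yz|.
\end{equation}

Fix such a point $y$ and a small $r>0$.
The points $z\in\bar B(y,r)$ satisfying \eqref{eq:iso} form a compact set.
Its image under $\log_y$ has full measure in $\bar B(o,r)$, and so is the whole ball.
Since $\psi$ is $1$-Lipschitz, \eqref{eq:iso} forces it to be isometric on the segment $yz$.
So in every direction at $y$ there is a geodesic on which $\psi$ is isometric.
It follows that the metric differential of $\psi$ is nondegenerate almost everywhere.
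Hence preimages of null sets under $\psi$ are null.

The same holds with any typical $y\in B'$ in place of $x$.
In particular, $\ell(y,z)$ is smooth for almost all $z\in B'$.
Thus \eqref{eq:iso} holds for almost all $z$ when $y$ is typical, and by continuity it holds for all $y,z\in B'$.
The image of $\psi$ is open by invariance of domain.
\end{proof}

\section{Singular tangent cones}\label{sec:cone}

Fix a strictly convex normed space $V$ of dimension $n$.
We say that a GNPC space is \textit{modeled on $V$} if all its regular tangent cones are isometric to $V$.
By Theorem \ref{thm:fg}, every nonempty open subset of such a space has dimension $n$.

\begin{lem}\label{lem:class}
If $X$ is modeled on $V$, then so is every tangent cone $T$ of $X$.
\end{lem}

\begin{proof}
Let $V'$ be the tangent norm at a regular point of $T$.
Then $\dim V'\le n$ by Theorem \ref{thm:fg}(2).
By a diagonal argument, $(V',0)$ is a limit of rescalings $(\lambda_jX,x_j)$, with $\lambda_j\to\infty$ and the $x_j$ convergent.
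Lemma \ref{lem:chart} gives $\varepsilon$-almost isometric maps from open subsets of $X$ to $V'$, for every $\varepsilon>0$.
Their derivatives at regular points are $\varepsilon$-almost isometric maps $V\to V'$.
Now apply Lemma \ref{lem:mu}.
\end{proof}

\subsection{Translations}\label{sec:trans}

Let $T$ be a cone.
A \textit{translation} of $T$ is an isometry with bounded displacement.
We denote the group of translations by $\Tr=\Tr(T)$ and its orbit through the vertex by $A=\Tr o$.
A \textit{flat} is a convex subset isometric to a normed space.
The next lemma is closely related to Bowditch's strip lemma \cite{Bo} and to the splitting theorem of \cite{FG2}.
We include a proof of the form we need.

\begin{lem}\label{lem:trans}
Let $T$ be a cone.
\begin{enumerate}
\item The group $\Tr$ is a vector space.
Its orbits are mutually isometric flats of dimension $\dim\Tr$, and $A$ is invariant under each $\delta_\lambda$.
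\item If a geodesic line $c$ is not contained in an orbit, then $\Tr c$ is a flat of dimension $\dim\Tr+1$, in which the orbits are parallel hyperplanes.
\item If $z\notin A$, then $\dim\Tr(T_zT)>\dim\Tr(T)$.
\end{enumerate}
\end{lem}

\begin{proof}
We use repeatedly that a bounded convex function on $\R$ is constant.

(1) A translation $\tau$ has constant displacement, since the displacement is convex and geodesics extend.
Applying this at the midpoint of $z$ and $\tau z$ shows that the points $\tau^iz$ lie on a line.
Write it as $t\mapsto\tau^tz$.
Two such lines stay at bounded, hence constant, distance.
So each $\tau^t$ is a translation.
If $\sigma$ is another translation, the lines $\sigma\tau^tz$ and $\tau^t\sigma z$ stay at bounded distance and agree at $t=0$.
Hence they coincide, and $\Tr$ is abelian.
Roots in $\Tr$ are unique, by uniqueness of geodesics.
Thus $\tau\mapsto\tau^t$ makes $\Tr$ a vector space, and the displacement is a norm on it.
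Each orbit is isometric to this normed space, and is convex by uniqueness of geodesics.
Finally, $\delta_\lambda\tau o=\tau^\lambda o$ by uniqueness of rays from $o$.

(2) Write $\Tr$ additively.
The function $s\mapsto d(\tau c(t+s),\tau'c(t'+s))$ is convex and bounded.
Hence $d(\tau c(t),\tau'c(t'))=N(\tau-\tau',t-t')$ for a symmetric subadditive function $N$.
Now $N(s\tau,st)$ is the distance between the points at time $s$ on the geodesics $c(st)$ and $(-s\tau)c(0)$.
So $N(s\tau,st)/s$ is nondecreasing in $s>0$.
Together with subadditivity, this makes $N$ homogeneous.
If $N$ vanished at a nonzero vector, $c$ would lie in an orbit.
Thus $N$ is a norm.

(3) Rescale $T$ about $z$ by factors $\lambda\to\infty$.
Along a subsequence, the translations $\tau^{1/\lambda}$ converge to translations of $T_zT$.
This embeds $\Tr(T)$ linearly in $\Tr(T_zT)$.
The maps $\delta_{1+1/\lambda}$ subconverge to a translation too, since their dilation factors tend to $1$ and their rescaled displacements tend to $|oz|$ on bounded sets.
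This translation moves the vertex in the direction of the ray through $z$.
By (2), applied to a line through $o$ and $z$, that direction is not tangent to the orbit $\Tr z$.
\end{proof}

\subsection{Euclidean norms}\label{sec:euc}

We say that a cone is \textit{Euclidean} if, for all $u,v\ne o$, the comparison angle at $o$ between $\delta_su$ and $\delta_tv$ is independent of $s$ and $t$.

\begin{lem}\label{lem:cn}
A GNPC space whose tangent cones are all Euclidean is locally CAT($0$).
\end{lem}

\begin{proof}
In a tiny ball, let $m$ be the midpoint of distinct points $x$ and $y$, and let $q\ne m$.
Let $\alpha$ and $\beta$ be the angles in $T_m$ between $\log_mq$ and $\log_mx$, $\log_my$, respectively.
The vertex is the midpoint of $\log_mx$ and $\log_my$.
Convexity of the distance from $\delta_R\log_mq$ gives $\cos\alpha+\cos\beta\le0$ as $R\to\infty$.
Since $\log_m$ is $1$-Lipschitz, the law of cosines yields
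\[|qx|^2+|qy|^2\ge2|qm|^2+\tfrac12|xy|^2.\]
This is the Bruhat--Tits inequality, which characterizes CAT($0$) spaces \cite[Chapter II.1]{BH}.
\end{proof}

\begin{prop}\label{prop:euc}
Every GNPC space modeled on Euclidean $\R^n$ is locally CAT($0$).
\end{prop}

\begin{proof}
By Lemmas \ref{lem:class} and \ref{lem:cn}, it suffices to show that every cone $T$ modeled on $\R^n$ is Euclidean.
We use descending induction on $\dim\Tr\le n$.
If $A=T$, then $T$ is a normed space and hence is $\R^n$.
Otherwise, by Lemma \ref{lem:trans}(3), the induction hypothesis and Lemma \ref{lem:cn}, the open set $T\setminus A$ is locally CAT($0$).
In particular, every flat that meets $T\setminus A$ is a Euclidean space.
So is $A$, being isometric to the other orbits.

Let $u,v\ne o$ and $\gamma=\gamma_{uv}$.
We claim that the comparison angle between $\delta_su$ and $\delta_tv$ is at most that between $u$ and $v$.
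Exchanging the two pairs then gives equality.

If $\gamma$ meets $A$, then by Lemma \ref{lem:trans} the points $o,u,v$ lie in a Euclidean flat, and the claim is clear.
It is also clear if $\gamma$ lies in a ray from $o$.
In the remaining case, take nearby parameters $t_1<t_2$ and $\lambda>1$ close to $1$.
The quadrilateral with vertices
\[\gamma(t_1),\quad\gamma(t_2),\quad\delta_\lambda\gamma(t_2),\quad\delta_\lambda\gamma(t_1)\]
lies in a CAT($0$) ball.
Since $\delta_\lambda$ preserves angles, the two angles along each radial side have sum at least $\pi$.
By the flat quadrilateral theorem \cite[II.2.11]{BH}, the quadrilateral spans a Euclidean trapezoid.
Its parallel sides have ratio $\lambda$, and its legs have lengths $(\lambda-1)d(o,\gamma(t_i))$.
So it is the part, between the scales $1$ and $\lambda$, of the sector spanned by a comparison triangle for $o,\gamma(t_1),\gamma(t_2)$.

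These trapezoids and their images under the maps $\delta_\mu$ overlap and fit together.
They give a length-preserving map from the sector spanned by a comparison triangle for $o,u,v$ onto $\{o\}\cup\bigcup_\mu\delta_\mu\gamma$, which commutes with dilations.
The sector is convex, so this map is $1$-Lipschitz.
This proves the claim.
\end{proof}

\subsection{Generic norms}\label{sec:gen}

\begin{lem}\label{lem:genfin}
If $V$ is generic, then $\Iso(V)$ is finite.
\end{lem}

\begin{proof}
Otherwise $\Iso(V)$ contains a circle.
Let $h$ be its element of order two.
If $h\ne-1$, the maps $(1\pm h)/2$ are projections of norm one, and one of them has rank between $2$ and $n-1$.
If $h=-1$, all weights of the circle action are odd.
If some weight $m$ has $|m|\ge3$, averaging over the subgroup of order $|m|$ gives a projection of norm one onto a proper subspace of dimension at least $2$.
If all weights are $\pm1$, then $V$ is a complex normed space.
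The Hahn--Banach theorem then gives a projection of norm one onto a complex line.
Each case contradicts genericity.
\end{proof}

\begin{lem}\label{lem:volrig}
Let $Z$ be a proper, geodesically complete BNPC space modeled on $V$.
Let $U\subset Z$ be an open set that is locally isometric to $V$, and let $y\in U$.
If the segment $yz$ lies in $U$ for $\Hn$-almost every $z$, then $Z$ is isometric to $V$.
\end{lem}

\begin{proof}
Let $\Omega$ be the open set of such points $z$, and put $\psi=\log_y$.
Geodesics in $U$ do not branch, so $\psi$ is injective on $\Omega$.
Developing a neighborhood of the segment $yz$ into $T_y$ shows that $\psi$ is a local isometry on $\Omega$.
Hence $\Hn(\psi^{-1}E)\le\Hn(E)$ for each Borel set $E$.

Let $z$ be regular and $r>0$.
The open set $\psi^{-1}B(\psi z,r)$ has measure at most $\omega_nr^n$.
It contains $B(z,r)$, whose measure is at least $\omega_nr^n$ by Theorem \ref{thm:fg}(1).
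Since nonempty open sets have positive measure, it is contained in $\bar B(z,r)$.
Therefore $|zz'|\le\|\psi z-\psi z'\|$ for all $z'$.
By the density of regular points, the $1$-Lipschitz surjection $\psi$ is an isometry.
\end{proof}

\begin{prop}\label{prop:gen}
Let $V$ be generic, and let $T$ be a cone modeled on $V$ with $\Tr\ne0$.
Then $T$ is isometric to $V$.
\end{prop}

\begin{proof}
We use descending induction on $k=\dim\Tr$.
If $k=n$, then Lemma \ref{lem:trans}(2) shows that every line lies in an orbit, and so $T=A$ is isometric to $V$.

Suppose that $1\le k\le n-1$; we derive a contradiction.
By Lemmas \ref{lem:class} and \ref{lem:trans}(3) and the induction hypothesis, every point of $U=T\setminus A$ is regular.
By Lemma \ref{lem:genfin} and Theorem \ref{thm:flat}, $U$ is locally isometric to $V$.

\step{Case 1: $k=n-1$}
By Lemma \ref{lem:trans}(2), each point of $U$ lies in an open half of an $n$-dimensional flat containing $A$.
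This half-space is open and closed in the manifold $U$, so it is a component of $U$.
A geodesic between different components meets $A$.
Applying Lemma \ref{lem:trans}(2) to it, we see that any two of the closed half-spaces together form a flat, necessarily isometric to $V$.
As $T$ is not a normed space, there are at least three of them, say $H_1,H_2,H_3$.

The reflection through $o$ in the flat $H_i\cup H_j$ is an isometry $H_i\to H_j$ that equals $-1$ on $A$.
Composing three such maps gives an isometry of $H_1$ that equals $-1$ on $A$.
It is affine, so it extends to a linear isometry $h$ of $H_1\cup H_2$.
Since $h$ preserves $H_1$, its remaining eigenvalue is $1$.
Then $(1-h)/2$ is a projection of norm one and rank $n-1$, a contradiction.

\step{Case 2: $k\le n-2$}
Fix $y\in U$ and put $\psi=\log_y$.
Let $S$ be the closed set of points $z$ such that the segment $yz$ meets $A$.
By Lemma \ref{lem:volrig}, $\Hn(S)>0$.

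Let $E\subset T_y$ be the subspace spanned by $\log_yo$ and the directions of the orbit $\Tr y$.
Its dimension is $k+1$.
For $z\in S$, Lemma \ref{lem:trans}(2) gives a $(k+1)$-dimensional flat $F_z$ containing $y$, $z$ and $A$.
The map $\psi$ sends $F_z$ isometrically onto $E$.
In particular, $\psi(S)\subset E$.

Choose a density point $z\in U$ of $S$ at which $\psi$ is differentiable.
The differential $d\psi:T_z\to T_y$ has norm at most one and takes values in $E$.
It maps the tangent space $E_z$ of $F_z$ isometrically onto $E$.
Thus $(d\psi|_{E_z})^{-1}\circ d\psi$ is a projection of norm one in $T_z\cong V$.
Its rank $k+1$ is between $2$ and $n-1$, a contradiction.
\end{proof}

\section{Proofs}\label{sec:prf}

\begin{proof}[Proof of Theorem \ref{thm:one}]
By Lemma \ref{lem:mfd}, the nonregular points form a set of Hausdorff dimension, and hence topological dimension, at most $n-2$.
Such a set does not disconnect a connected $n$-manifold \cite[Chapter IV]{HW}.
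So the set of regular points is connected.
By Theorem \ref{thm:ber}, the isometry class of the tangent cone is locally constant on this set, and is therefore constant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:two}]
By Theorem \ref{thm:one}, $X$ is modeled on $V$.
Part (1) follows from Proposition \ref{prop:euc}.
For (2), Theorem \ref{thm:flat} shows that the regular set is open and locally isometric to $V$.
Its complement has the stated dimension by Theorem \ref{thm:one}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gen}]
Tangent cones are uniquely geodesic, so $V$ is strictly convex.
By Theorem \ref{thm:one}, $X$ is modeled on $V$.
We show that every tangent cone $T=T_p$ is isometric to $V$.
If $\Tr(T)\ne0$, this is Proposition \ref{prop:gen}.

Suppose that $\Tr(T)=0$.
By Lemmas \ref{lem:class} and \ref{lem:trans}(3) and Proposition \ref{prop:gen}, every point of $T\setminus\{o\}$ is regular.
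By Lemma \ref{lem:genfin} and Theorem \ref{thm:flat}, this set is locally isometric to $V$.
It is simply connected by Lemma \ref{lem:mfd}, since $n\ge3$.
Local isometries of $V$ are affine, so there is a developing map $D:T\setminus\{o\}\to V$, which is a local isometry.

The map $D$ sends each open ray from $o$ isometrically to an open ray of $V$.
The initial point of this ray depends continuously on the given ray.
In fact it is constant: any two rays are joined by a rectifiable path in $T\setminus\{o\}$, and the images of this path under $\delta_\lambda$ have length tending to zero as $\lambda\to0$.
We may therefore put $D(o)=0$.
Then $D$ restricts to a local homeomorphism from the compact, connected unit sphere of $T$ to the unit sphere of $V$.
This is a covering, and hence a homeomorphism.
So $D:T\to V$ is a length-preserving homeomorphism, that is, an isometry.
This contradicts $\Tr(T)=0$.

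Thus every point of $X$ is regular, and Theorem \ref{thm:flat} shows that $X$ is locally isometric to $V$.
If $X$ is globally BNPC, it is proper and geodesically complete, and Lemma \ref{lem:volrig} applies with $U=X$.
\end{proof}

\section{Problems}\label{sec:prob}

Our results do not describe the spaces whose tangent norm is not Euclidean but has an infinite isometry group.
In the smooth case these are covered by \cite{IL} and \cite{Sz}.
Proposition \ref{prop:par} gives parallel transport in this setting too, but only along nondegenerate geodesics.

\begin{prob}
Does every regular point of a GNPC space have a neighborhood that carries a CAT($0$) metric with the same constant-speed geodesics?
\end{prob}

The restriction to regular points is necessary, as the $\ell^p$ cube complexes show.
Those examples also suggest a refinement of Theorem \ref{thm:two}(2).

\begin{prob}
Suppose that the tangent norm of a locally BNPC manifold has a finite isometry group.
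Is the manifold locally isometric to a complex of polytopes in that normed space?
\end{prob}

\begin{thebibliography}{HHP}

\bibitem[An]{An}
P.~D. Andreev, \textit{Normed space structure on a Busemann G-space of cone type}, Math. Notes \textbf{101} (2017).

\bibitem[BG]{BG}
A.~P. Bosznay and B.~M. Garay, \textit{On norms of projections}, Acta Sci. Math. (Szeged) \textbf{50} (1986), 87--92.

\bibitem[Bo]{Bo}
B.~H. Bowditch, \textit{Minkowskian subspaces of non-positively curved metric spaces}, Bull. London Math. Soc. \textbf{27} (1995), 575--584.

\bibitem[BH]{BH}
M.~R. Bridson and A.~Haefliger, \textit{Metric spaces of non-positive curvature}, Grundlehren Math. Wiss. 319, Springer, 1999.

\bibitem[FG1]{FG1}
T.~Fujioka and S.~Gu, \textit{Topological regularity of Busemann spaces of nonpositive curvature}, arXiv:2504.14455.

\bibitem[FG2]{FG2}
T.~Fujioka and S.~Gu, \textit{Geodesically complete Busemann spaces of nonpositive curvature}, arXiv:2612.16269.

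\bibitem[FG3]{FG3}
T.~Fujioka and S.~Gu, \textit{Finsler structure of Busemann G-spaces}, arXiv:2606.13346.

\bibitem[FT]{FT}
T.~Fujioka and K.~Tashiro, \textit{Busemann and MCP}, arXiv:2602.05740.

\bibitem[HHP]{HHP}
T.~Haettel, N.~Hoda and H.~Petyt, \textit{$\ell^p$ metrics on cell complexes}, J. London Math. Soc. (2025).

\bibitem[HW]{HW}
W.~Hurewicz and H.~Wallman, \textit{Dimension theory}, Princeton University Press, 1941.

\bibitem[IL]{IL}
S.~Ivanov and A.~Lytchak, \textit{Rigidity of Busemann convex Finsler metrics}, Comment. Math. Helv. \textbf{94} (2019), 855--868.

\bibitem[Ki]{Ki}
B.~Kirchheim, \textit{Rectifiable metric spaces: local structure and regularity of the Hausdorff measure}, Proc. Amer. Math. Soc. \textbf{121} (1994), 113--123.

\bibitem[LN]{LN}
A.~Lytchak and K.~Nagano, \textit{Geodesically complete spaces with an upper curvature bound}, Geom. Funct. Anal. \textbf{29} (2019), 295--342.

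\bibitem[Pe]{Pe}
A.~Petrunin, \textit{Parallel transportation for Alexandrov space with curvature bounded below}, Geom. Funct. Anal. \textbf{8} (1998), 123--148.

\bibitem[Sz]{Sz}
Z.~I. Szab\'o, \textit{Positive definite Berwald spaces}, Tensor (N.S.) \textbf{35} (1981), 25--39.

\end{thebibliography}

\end{document}
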